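\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\F{\mathcal F}
\newcommand\g{\mathbf g}
\newcommand\e{\mathbf e}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title[Localisation of the generalised dimer model]{Localisation and surface tension of the honeycomb dimer model in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the higher-dimensional honeycomb dimer model of Linde, Moore, and Nordahl, and sharpen results of Lammers on its variance and its surface tension.
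First, the model is localised at slope zero in every dimension $d\geq3$, and more generally whenever four tile densities coincide. At slope zero the covariance is $O(|x-y|^{2-d})$ and translation symmetry is broken.
Second, the same proof localises all even convex integer-valued gradient models on $\Z^d$, $d\geq3$, at slope zero, as well as uniform graph homomorphisms. In particular, proper three-colourings of $\Z^3$ have several measures of maximal entropy.
Finally, we give an explicit modulus of strict convexity for the surface tension, valid at all interior slopes, and show that for $d\geq3$ it cannot be replaced by a polynomial one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Integer-valued height functions with a convex interaction are expected to be \emph{localised} in dimension $d\geq3$: the heights themselves, and not just their gradients, should have an infinite-volume limit. Sheffield conjectured this for all slopes~\cite[Section~10.2.2]{Sheffield}. The known cases need either a special interaction or a large parameter. At slope zero, infrared bounds apply to potentials $V$ for which $e^{-V}$ satisfies suitable positive definiteness conditions~\cite{BFL,EL,Han}. Uniform graph homomorphisms $\Z^d\to\Z$ are localised for large $d$~\cite{Peled,GKRS}, and are conjectured to be so for all $d\geq3$, see~\cite{CPST}. Adhikari, Gheissari, and Peled~\cite{AGP} recently treated slopes with two vanishing coordinates, at low temperature in those two directions.

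This article concerns a model which has hard constraints and no temperature. It was introduced by Linde, Moore, and Nordahl~\cite{LMN}, whose simulations for $d=3$ suggested bounded fluctuations. Lammers~\cite{Lammers} developed its general theory. He expressed the variance as an expected number of surrounding boundaries, bounded it linearly in the distance, and gave a simplified proof of Sheffield's theorem that the surface tension is strictly convex. That theorem was later extended to many other models~\cite{LT}. We know of no earlier proof of localisation for this model, and of no modulus of convexity beyond the solvable case $d=2$~\cite{CKP}.

\subsection{The model}
Put $N:=d+1$. Let $\g_1,\dots,\g_N$ be the orthogonal projections of the standard basis of $\R^N$ onto $H:=\{x:\sum_ix_i=0\}$. They span the \emph{simplicial lattice} $X=X^d$, which has edges $\{x,x+\g_i\}$ and graph distance $|x-y|$. A \emph{height function} is a map $f:X\to\Z$ with $f(0)\in N\Z$ and
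\[f(x+\g_i)-f(x)\in\{1,-d\}.\]
The edges with increment $-d$ form its \emph{tiling}, which is a lozenge tiling if $d=2$. Let $\Omega$ be the set of height functions, and $\Omega(R,b)$ the set of those which equal $b$ off a finite set $R$. Write $\gamma_R(\cdot,b)$ for the uniform measure on $\Omega(R,b)$. A \emph{Gibbs measure} is invariant under all kernels $\gamma_R$; a \emph{gradient Gibbs measure} is the same for functions modulo constants.

A linear form $s$ on $H$ has \emph{tile densities} $\rho_i(s):=(1-s(\g_i))/N$, which sum to one. The simplex of slopes is $\mathcal S:=\{s:\min_i\rho_i(s)\geq0\}$. For $s\in\mathcal S$ and $a\in\R$, let $\lfloor s+a\rfloor$ be the largest height function below $s+a$. With $\Pi_n:=\{\sum_{i\leq d}k_i\g_i:-n\leq k_i<n\}$, the \emph{surface tension} is
\[\sigma(s)=\sigma_d(s):=-\lim_{n\to\infty}|\Pi_n|^{-1}\log|\Omega(\Pi_n,\lfloor s\rfloor)|.\]

\subsection{Reflections and the infrared bound}
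A family of parallel mirrors cuts the lattice into layers which form a reversible Markov chain. This bounds the variance of a linear functional of the gradient by a sum of contributions from single layers. Such an inequality appears in the appendix of Fr\"ohlich, Simon, and Spencer~\cite{FSS}, see also~\cite{Han}, where the single-layer terms are then estimated using the special form of the interaction. We instead apply the inequality again, with mirrors at an angle of $\pi/3$ to the first ones, and repeat until only single vertices are left. This uses nothing about the interaction except its symmetry and its range.

We derive the inequality from the forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ}. The use of oblique mirrors is close in spirit to the sliding-scale infrared bound of Aizenman and Duminil-Copin~\cite{ADC}.

\subsection{Main results}
First, let $d\geq3$, and suppose that four tile densities of the interior slope $s$ are equal, as they are for $s=0$. We construct a Gibbs measure of slope $s$ with
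\[\Var f(x)\leq22(d+1)^2\qquad\text{for all $x\in X$}\]
(Theorem~\ref{thm:loc}). For these slopes, the bound $(d+1)^2|x-y|$ of~\cite{Lammers} on the variance of $f(y)-f(x)$ improves to $89(d+1)^2$. At slope zero the covariance is $O(|x-y|^{2-d})$, and the tiling has at least $d+1$ distinct periodic phases (Theorem~\ref{thm:zero}).

Second, the method applies to the cubic lattice. It proves localisation at slope zero for every even convex potential and every $d\geq3$, and it settles the conjecture on graph homomorphisms (Theorems~\ref{thm:cubic} and~\ref{thm:hom}).

Finally, we make strict convexity quantitative, with no symmetry assumption. Suppose that some tile density of $s_1$ and $s_2$ differs by $\eps$, and that all tile densities of their midpoint $s$ are at least $\delta$. Then
\[\sigma(s_1)+\sigma(s_2)-2\sigma(s)\geq\exp(-C\delta^{-2d}\eps^{-1})\]
(Theorem~\ref{thm:modulus}). For $d\geq3$ there are slopes with $\delta\asymp\eps$ at which the left side is at most $Ce^{-c/\eps}$, so no bound polynomial in $\delta$ and $\eps$ holds (Theorem~\ref{thm:flat}).

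Two things are not proved. We do not obtain localisation at slopes without four equal densities; for $d=3$ only slope zero is covered. Also, under the planar boundary condition $\lfloor s\rfloor$ we bound the fluctuations of the dimer model by a logarithm, and not by a constant (Corollary~\ref{cor:finite}).

\subsection{Structure of the article}
Section~\ref{sec:walls} constructs a confined measure which has all the required symmetries. Section~\ref{sec:IR} contains the infrared bound, and Section~\ref{sec:var} removes the confinement. Section~\ref{sec:cubic} treats the cubic lattice. Sections~\ref{sec:convex} and~\ref{sec:flat} concern the surface tension. Unless stated otherwise, $c,C>0$ depend only on $d$.

\section{Random height functions between two walls}\label{sec:walls}

\subsection{Basic properties}
Write $x\in X$ as $\sum_ik_i\g_i$ with $\min_ik_i=0$, and put $\|x\|_+:=\sum_ik_i$. Height functions are exactly the functions with $f(x)\equiv\|x\|_+\pmod N$ and $f(y)-f(x)\leq\|y-x\|_+$. They are closed under $\vee$ and $\wedge$, and $|\Omega(R,b)|\leq2^{|R|}$. The least and greatest elements of $\Omega(R,b)$ are
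\begin{equation}\label{eq:ext}
x\mapsto\max_{y\notin R}\big(b(y)-\|y-x\|_+\big),\qquad x\mapsto\min_{y\notin R}\big(b(y)+\|x-y\|_+\big).
\end{equation}
For $s\in\mathcal S$ we have
\begin{equation}\label{eq:slack}
\|x\|_+-s(x)=N\sum\nolimits_ik_i\rho_i(s)\geq N|x|\min\nolimits_i\rho_i(s).
\end{equation}
If $k\equiv\|v\|_+\pmod N$, then $\tau_{v,k}f:=f(\cdot-v)+k$ defines a bijection of $\Omega$.

\subsection{The maximal measure}
Fix $s$ in the interior of $\mathcal S$ and an integer $M\geq2N$. Let $U(u):=|u|/M$ for $|u|\leq M$, and $U(u):=\infty$ otherwise. For $a\in\R$, the \emph{confined model} lives on $\Omega_{M,a}:=\{f\in\Omega:|f-s-a|\leq M\}$. Its kernel $\gamma^a_R(\cdot,b)$ gives to $f\in\Omega(R,b)$ a probability proportional to
\[w_a(f):=\prod_{x\in R}e^{-U(f(x)-s(x)-a)}.\]
Convexity of $U$ implies that
\begin{equation}\label{eq:Holley}
w_a(f)\,w_{a'}(f')\leq w_a(f\wedge f')\,w_{a'}(f\vee f')\qquad\text{for $a\leq a'$.}
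\end{equation}
By the four functions theorem~\cite{AD}, $\gamma_R^a(\cdot,b)$ therefore satisfies the FKG inequality and is stochastically increasing in $a$ and $b$.

The greatest element of $\Omega_{M,a}$ is $\lfloor s+a+M\rfloor$. With this boundary condition, $\gamma_R^a$ decreases as $R\uparrow X$ to a measure $\nu_{M,a}$. This is the largest Gibbs measure of the confined model. Hence it is extremal, so that it is tail trivial, and it inherits each order-preserving symmetry of the model. It increases with $a$, and
\begin{equation}\label{eq:shift}
\tau_{v,k}\,\nu_{M,a}=\nu_{M,a+k-s(v)}.
\end{equation}
Write $\nu_M:=\nu_{M,0}$ and $m(x):=\nu_M(f(x))$. Let $b^-$ and $b^+$ be the least and greatest elements of $\Omega_{M,0}$.

The first part of the next lemma is the ordering of translates familiar from Aubry--Mather theory. The second follows~\cite[Lemma~8.2.4]{Sheffield}.

\begin{lemma}\label{lem:basic}
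We have $|m(y)-m(x)-s(y-x)|\leq N$ for all $x,y$. The $\nu_M$-law of $f(x)$ is log-concave on its coset of $N\Z$.
\end{lemma}

\begin{proof}
Put $v:=y-x$ and choose $k\equiv\|v\|_+$ with $0\leq k-s(v)<N$. Monotonicity in $a$ and~\eqref{eq:shift} give $m(x)+k\geq m(y)$. Exchanging $x$ and $y$ gives the other inequality.

Let $p$ be the law of $f(x)$ under $\gamma_R^0(\cdot,b^+)$, and let $l>k$. Apply the four functions theorem to~\eqref{eq:Holley}, with $a=0$ and $a'=N$, for the functions $f\in\Omega(R,b^+)$ with $f(x)=l$ and $f'\in\Omega(R,b^++N)$ with $f'(x)=k$. The result is $p(l)p(k-N)\leq p(k)p(l-N)$. Now let $R\uparrow X$.
\end{proof}

\subsection{The Markov property for half-spaces}
A \emph{root} is a vector $\alpha=\g_i-\g_j=\e_i-\e_j$ with $i\neq j$. The function $(\alpha,\cdot)$ is integer-valued on $X$ and changes by at most one along an edge. Its level sets are called \emph{layers}. The reflection in layer $n$,
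\[\theta_nx:=x-((\alpha,x)-n)\alpha,\]
preserves $\Omega$. If $s(\alpha)=0$, then $\theta_n$ and the translation by $\alpha$ preserve $\nu_M$. Let $\F_n$, $\F_{\leq n}$, and $\F_{\geq n}$ be generated by the heights in the indicated layers.

The following global Markov property is classical for attractive spin systems~\cite{Follmer,Goldstein}. We include a proof because of the hard constraints.

\begin{lemma}\label{lem:Markov}
Under $\nu_M$, the $\sigma$-algebras $\F_{\leq n}$ and $\F_{\geq n}$ are independent given $\F_n$. Moreover, $\Cov(f(x),f(y)\mid\F_n)\geq0$ for all $x,y$.
\end{lemma}

\begin{proof}
Let $f^*$ be the greatest element of $\Omega_{M,0}$ which equals $f$ on the layers $\leq n$. It increases with $f$. Its values on the layers $\geq n$ are $\F_n$-measurable, because no edge jumps over layer $n$.

Let $F$ be an increasing local function of the layers $>n$. For finite $R$, let $R'$ be the part of $R$ in those layers, and put $\Phi_R(f):=\gamma^0_{R'}(F,f^*)$. This function is increasing and $\F_n$-measurable. The Gibbs property and monotonicity give
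\[\nu_M(F\mid\F_{\leq n})\leq\Phi_R.\]
Under $\gamma_R^0(\cdot,b^+)$ we have $f^*=f$ off $R'$. Therefore
\[\nu_M(\Phi_R)\leq\gamma_R^0(\Phi_R,b^+)=\gamma_R^0(F,b^+)\to\nu_M(F)\qquad\text{as $R\uparrow X$.}\]
The two displays show that $\Phi_R\to\nu_M(F\mid\F_{\leq n})$ in $L^1$, so the limit is $\F_n$-measurable. Increasing functions span all local functions, and independence follows.

For $x,y$ in the layers $>n$, apply this convergence to $f(x)+t$, $f(y)+t$, and their product, with $t$ a large constant. The FKG inequality for $\gamma^0_{R'}$ then gives the sign of the covariance. The other side is treated in the same way, and in the remaining cases the conditional covariance is zero.
\end{proof}

\section{The infrared bound}\label{sec:IR}

In this section we work in $\nu_M$, and assume that $\rho_1(s)=\dots=\rho_{r+1}(s)$ for some $3\leq r\leq d$. Let $Q_r$ be the lattice with basis $\alpha_i:=\g_i-\g_{i+1}$, $1\leq i\leq r$. Then $s$ vanishes on $Q_r$, and $(\alpha_i,\alpha_{i+1})=-1$. Let $G_r$ be the Green function of the random walk on $Q_r$ whose steps are uniform on the roots in $Q_r$. The lattice $Q_3$ is face-centred cubic, and $G_3(0)=1.3446\ldots$ by~\cite{Watson}.

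Fix a coset $Y=x+Q_r$. For finitely supported $a:Y\to\R$ and a root $\alpha\in Q_r$, put
\[D_\alpha(a):=\sum_{y\in Y}a(y)\big(f(y+\alpha)-f(y)\big).\]

\begin{lemma}\label{lem:LZ}
Let $\alpha,\beta\in Q_r$ be roots with $(\alpha,\beta)=-1$, and let $a_n$ be the restriction of $a$ to the layer $\{(\alpha,\cdot)=n\}$. Then
\[\|D_\alpha(a)\|_2^2\leq4\sum_n\|D_\beta(a_n)\|_2^2,\qquad\|D_\alpha(a)\|_2^2\leq2\sum_n\|D_\alpha(a_n)\|_2^2.\]
\end{lemma}

\begin{proof}
Define
\[A_n^+:=\sum_ya_{n-1}(y)f(y+\alpha),\qquad A_n^-:=\sum_ya_{n-1}(y)f(y).\]
These variables depend on the layers $n+1$ and $n-1$ respectively. The reflection $\theta_n$ exchanges them and fixes layer $n$ pointwise. With Lemma~\ref{lem:Markov}, this gives
\[\E(A_n^+\mid\F_{\leq n})=\E(A_n^+\mid\F_n)=\E(A_n^-\mid\F_n)=\E(A_n^-\mid\F_{\geq n}).\]
Let $\Delta_n^\pm$ be $A_n^\pm$ minus this common value. Then
\[D_\alpha(a)=\sum_n\Delta_n^+-\sum_n\Delta_n^-.\]
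The $\Delta_n^+$ are martingale differences for increasing $n$, and the $\Delta_n^-$ for decreasing $n$. Also $\|\Delta_n^+\|_2=\|\Delta_n^-\|_2$ by reflection. Hence
\begin{equation}\label{eq:mart}
\|D_\alpha(a)\|_2^2\leq4\sum_n\|\Delta_n^+\|_2^2.
\end{equation}

If $y$ lies in layer $n-1$, then $y+\alpha+\beta$ lies in layer $n$. Conditional expectation is an orthogonal projection, so
\[\|\Delta_n^+\|_2\leq\Big\|A_n^+-\sum_ya_{n-1}(y)f(y+\alpha+\beta)\Big\|_2=\|D_\beta(a_{n-1})\|_2,\]
where we translated by $\alpha$ in the last step. This proves the first inequality. For the second, note that $\Delta_n^-$ is $\F_{\leq n}$-measurable and hence orthogonal to $\Delta_n^+$. Thus $\|D_\alpha(a_{n-1})\|_2^2=2\|\Delta_n^+\|_2^2$, and we use~\eqref{eq:mart} again.
\end{proof}

\begin{proposition}\label{prop:IR}
Let $\kappa$ be the maximum of $\E(f(x+\alpha)-f(x))^2$ over the roots $\alpha\in Q_r$. Then
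\[\Var\sum_{y\in Y}a(y)f(y)\leq4^{r-1}\kappa\sum_{y,z\in Y}a(y)a(z)G_r(y-z).\]
\end{proposition}

\begin{proof}
Apply the first inequality of Lemma~\ref{lem:LZ} successively to the pairs $\alpha_i,\alpha_{i+1}$ for $1\leq i<r$, and then the second inequality to $\alpha_r$. This splits $a$ according to the values of $(\alpha_1,y),\dots,(\alpha_r,y)$. These values determine $y\in Y$, so each piece is supported on one vertex. We obtain
\begin{equation}\label{eq:gradient}
\|D_\alpha(a)\|_2^2\leq2\cdot4^{r-1}\kappa\sum_y|a(y)|^2
\end{equation}
for $\alpha=\alpha_1$. Relabelling the coordinates gives it for every root in $Q_r$. It extends to complex $a$ on taking real and imaginary parts.

The field $(f(x+q))_{q\in Q_r}$ is bounded and stationary. Let $S$ be the spectral measure of its covariance, and $dp$ the Haar probability measure on the dual torus. The functions $|\hat a|^2$ are uniformly dense among the nonnegative continuous functions, so~\eqref{eq:gradient} says that
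\[(1-\cos(p,\alpha))\,S(dp)\leq4^{r-1}\kappa\,dp.\]
Averaging over $\alpha$ replaces the cosine by the characteristic function $\varphi(p)$ of one step of the walk, and $\varphi(p)<1$ for $p\neq0$. By tail triviality the covariance vanishes at infinity, so $S$ has no atom at $0$. Therefore $S(dp)\leq4^{r-1}\kappa\,dp/(1-\varphi(p))$, which is the claim.
\end{proof}

Since $f(x+\alpha)-f(x)\in\{0,\pm N\}$, we have $\kappa\leq N^2$. Let $\bar f_n(x)$ be the average of $f$ over $x+B_n$, where $B_n:=\{\sum_{i\leq r}k_i\alpha_i:0\leq k_i<n\}$. As $16G_3(0)<22$ and $G_r(q)=O(|q|^{2-r})$, we get, uniformly in $M$ and $x$,
\begin{equation}\label{eq:var}
\Var f(x)\leq22N^2,\qquad\Var\bar f_n(x)\leq Cn^{2-r}.
\end{equation}

\section{The variance and covariance structure}\label{sec:var}

\subsection{Localisation}

\begin{theorem}\label{thm:loc}
Let $d\geq3$, and let $s$ be an interior slope with four equal tile densities. There is a Gibbs measure $\nu$ on $\Omega$ such that, for all $x\in X$ and $u\geq0$,
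\[|\nu(f(x))-s(x)|\leq2N,\qquad\Var_\nu f(x)\leq22N^2,\qquad\nu(|f(x)-s(x)|\geq Nu)\leq Ce^{-cu}.\]
Here $c$ and $C$ are absolute constants.
\end{theorem}

We first show that $\nu_M$ stays near the midplane between the walls.

\begin{lemma}\label{lem:centre}
For such a slope and every $M\geq2N$, we have $0\leq m(0)\leq22N$.
\end{lemma}

\begin{proof}
The map which sends $f$ to $x\mapsto-f(-x)$ is an order-reversing symmetry of the confined model. It takes $\nu_M$ to the smallest Gibbs measure, so $m(0)\geq-m(0)$.

Suppose that $m(0)>22N$. Then $m-s>21N$ everywhere by Lemma~\ref{lem:basic}, and Chebyshev's inequality gives $\nu_M(f(x)-s(x)<N)<1/16$. Hence, with $\gamma^0_{\Pi_n}(\cdot,b^+)$-probability at least $3/4$, we have $f-s\geq N$ on at least three quarters of $\Pi_n$. Likewise, with $\gamma^0_{\Pi_n}(\cdot,b^-)$-probability at least $3/4$, a sample $f'$ has $f'-s\leq-N$ on at least three quarters of $\Pi_n$. For any such $f$ and $f'$,
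\[e^{N|\Pi_n|/M}\,w_0(f)\,w_0(f')\leq w_0\big(f\wedge(f'+N)\big)\,w_N\big(f\vee(f'+N)\big).\]
Indeed,~\eqref{eq:Holley} holds vertex by vertex, with a spare factor $e^{2N/M}$ on at least half of the vertices. Write $Z(b)$ for the sum of $w_0$ over $\Omega(\Pi_n,b)$. The four functions theorem gives
\begin{equation}\label{eq:Z}
\tfrac9{16}\,e^{N|\Pi_n|/M}Z(b^+)Z(b^-)\leq Z(b^-+N)Z(b^+-N).
\end{equation}

On the other hand, take a confined function with boundary condition $b^+-N$, and replace it by its maximum with the least element of $\Omega(\Pi_n,b^+)$. By~\eqref{eq:ext} and~\eqref{eq:slack}, this alters it in $\Pi_n$ only on a collar whose width does not depend on $n$. So $Z(b^+-N)\leq e^{O(n^{d-1})}Z(b^+)$, and similarly $Z(b^-+N)\leq e^{O(n^{d-1})}Z(b^-)$. This contradicts~\eqref{eq:Z} for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
By Lemmas~\ref{lem:basic} and~\ref{lem:centre} and by~\eqref{eq:var}, the $\nu_M$-law of $(f(x)-s(x))/N$ is log-concave, with mean and variance bounded by absolute constants. It therefore has uniform exponential tails. Along a subsequence $M\to\infty$, the measures $\nu_M$ converge locally, together with all their moments. For fixed $R$ and fixed heights on the outer vertex boundary $\partial R$, the weight $w_0$ tends to one. Hence the limit is a Gibbs measure. Subtract a multiple of $N$ so that the mean of $f(0)$ lies in $[0,N)$, and call the result $\nu$. The bound on the mean follows from Lemma~\ref{lem:basic}.
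\end{proof}

\begin{corollary}\label{cor:finite}
Let $s$ be as in Theorem~\ref{thm:loc}.
\begin{enumerate}
\item There is a shift-invariant gradient Gibbs measure of slope $s$ in which, for all $x,y$, the variable $f(y)-f(x)-s(y-x)$ has variance at most $89N^2$ and uniform exponential tails.
\item For every finite $R$ and $u\geq0$, we have $\gamma_R(\{\max_R|f-s|>u\},\lfloor s\rfloor)\leq C|R|e^{-cu}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Under $\nu$, the variable in (1) has mean in $[-N,N]$ and variance at most $88N^2$. Average the gradient law of $\nu$ over the shifts in $\Pi_n$ and take a subsequential limit. In the limit the mean is additive in $y-x$ and bounded, hence zero.

For (2), fix $j\in\mathbb N$ and sample $b$ from $\nu$. If $b\geq s-Nj$ on $\partial R$, then $\gamma_R(\cdot,b+Nj)$ dominates $\gamma_R(\cdot,\lfloor s\rfloor)$ on $R$. Therefore
\[\nu\big(\min_{\partial R}(f-s)\geq-Nj\big)\,\gamma_R\big(\{\max_R(f-s)>2Nj\},\lfloor s\rfloor\big)\leq\nu\big(\max_R(f-s)>Nj\big).\]
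Apply a union bound to both $\nu$-probabilities. The minimum is handled in the same way.
\end{proof}

Theorem~\ref{thm:loc} also gives a geometric statement, through the variance identity of~\cite[Section~5]{Lammers}. Take any finite set with connected complement, draw a boundary condition from $\nu$, and sample two independent height functions inside. The expected number of boundaries of their difference which surround a given vertex is then at most $44$.

\subsection{Slope zero}

\begin{theorem}\label{thm:zero}
Let $d\geq3$ and $s=0$. The measure $\nu$ is invariant under the index-$N$ sublattice $Q_d$, and
\[0\leq\Cov_\nu(f(x),f(z))\leq C|x-z|^{2-d}\qquad(x\neq z).\]
The translates of the law of the tiling by $0,\g_1,\dots,d\g_1$ are mutually singular.
\end{theorem}

\begin{proof}
Take $r=d$ in Section~\ref{sec:IR}. Invariance is inherited from $\nu_M$. It suffices to bound the covariance $\Gamma$ of $\nu_M$ uniformly in $M$. It is nonnegative by FKG. If $x$ and $y$ lie weakly on the same side of layer $n$, then Lemma~\ref{lem:Markov} gives an inequality of Messager--Miracle-Sol\'e type~\cite{MMS}:
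\[\Gamma(x,y)-\Gamma(x,\theta_ny)=\E\Cov(f(x),f(y)\mid\F_n)\geq0.\]
In particular, $\Gamma(x,x+v)$ is symmetric in the $N$ coordinates of $v$, and
\[\Gamma(x,x+v)\leq\Gamma(x,x+v-\e_i+\e_j)\qquad\text{whenever $v_i>v_j$.}\]

Let $v'\in v+Q_d$ satisfy $\|v'\|_\infty\leq\|v\|_\infty/d^2$. For $1\leq k\leq d$, the $k$ largest coordinates of $v$ sum to at least $\|v\|_\infty/d$, so $v$ majorises $v'$. By Muirhead's lemma, $v'$ is then reached from $v$ by such unit transfers and permutations. Hence $\Gamma(x,x+v)\leq\Gamma(x,x+v')$.

We may assume that $|x-z|$ is large. Pick $y\in z+Q_d$ with $|y-x|\leq d$, and let $n$ be the integer part of $c|x-z|$, with $c$ small. For all $q,q'\in B_n$ we then have
\[\Gamma(x,z)\leq\Gamma(x,y+q'-q)=\Gamma(x+q,y+q').\]
Averaging and using~\eqref{eq:var} gives $\Gamma(x,z)\leq\Cov(\bar f_n(x),\bar f_n(y))\leq Cn^{2-d}$.

Finally, by~\eqref{eq:var}, the average $N^{-1}\sum_{k=0}^d\bar f_n(k\g_1)$ converges $\nu$-almost surely along dyadic $n$ to a constant $\chi$. Under $\tau_{j\g_1,j}\nu$ the limit is $\chi+j$. The tiling determines $f$ up to a constant in $N\Z$, so it determines this limit modulo $N$. This proves mutual singularity.
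\end{proof}

\section{The cubic lattice}\label{sec:cubic}

On $\Z^d$ with $d\geq3$, call the twelve vectors $\pm\e_i\pm\e_j$, $1\leq i<j\leq3$, roots. They form a copy of the roots of $Q_3$, with
\[\alpha_1=\e_2-\e_3,\qquad\alpha_2=\e_1-\e_2,\qquad\alpha_3=\e_2+\e_3.\]
Again no edge jumps over a layer, and each reflection $\theta_n$ is an automorphism of the graph which preserves its bipartition. These are the geometric facts that were used in Lemma~\ref{lem:Markov} and Section~\ref{sec:IR}.

\begin{theorem}\label{thm:cubic}
Let $d\geq3$, and let $V:\Z\to[0,\infty]$ be even and convex with $V(0)=0$, $V(1)<\infty$, and $V\not\equiv0$. The model on functions $f:\Z^d\to\Z$ with Hamiltonian $\sum_{x\sim y}V(f(x)-f(y))$ has a shift-invariant Gibbs measure in which $f(0)$ has exponential tails.
\end{theorem}

\begin{proof}
Construct $\nu_M$ as in Section~\ref{sec:walls}, with $s=0$, with $1$ in place of $N$, and with the factors $e^{-V}$ included in the weights. Convexity of $V$ preserves~\eqref{eq:Holley}. The measure $\nu_M$ is shift-invariant, and log-concavity, Lemma~\ref{lem:Markov}, and Proposition~\ref{prop:IR} with $r=3$ hold with the same proofs. The one new point is to bound $\kappa$ uniformly in $M$.

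Consider a box $R$ of side $n$ with boundary condition $M$. The function $(M-\operatorname{dist}(\cdot,R^{\mathsf c}))\vee0$ shows that the partition function is at least $e^{-O(n^{d-1})}$. So the mean energy is at most the Shannon entropy plus $O(n^{d-1})$. The increments in direction $\e_1$ determine $f$, so this entropy is at most
\[\sum_{x\in R}\Big(\tfrac12\E V\big(f(x)-f(x-\e_1)\big)+\log\sum_{k\in\Z}e^{-V(k)/2}\Big).\]
Letting $n\to\infty$ bounds $\nu_M(V(f(\e_1)-f(0)))$ uniformly in $M$. Since $V$ grows at least linearly, the first absolute moment of $f(\e_1)-f(0)$ is bounded as well.

The law of $f(\e_1)-f(0)$ is log-concave. To see this, subtract $f(0)$ from all heights and regard $-f(0)$ as the height of an extra vertex. The finite-volume energy is then a sum of convex functions of height differences, with the origin pinned, and the argument of Lemma~\ref{lem:basic} applies. Thus the second moment is bounded too, and so is $\kappa$.

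It follows that $\Var f(0)\leq22\kappa$ is bounded. The proof of Lemma~\ref{lem:centre} now bounds the mean, with a constant depending on $\kappa$; in its last step we take the maximum with $M-\operatorname{dist}(\cdot,R^{\mathsf c})$. Conclude as in Theorem~\ref{thm:loc}, where the kernels now converge by dominated convergence.
\end{proof}

A \emph{homomorphism} is a function $f:\Z^d\to\Z$ which is even on even vertices and changes by $\pm1$ along each edge.

\begin{theorem}\label{thm:hom}
Let $d\geq3$, and let $R\subset\Z^d$ be a finite set such that $\partial R$ consists of even vertices. A uniform homomorphism on $R$ with zero boundary values satisfies $\E f(x)^2\leq C$ for all $x\in R$, with $C$ an absolute constant. Moreover, proper three-colourings of $\Z^d$ have at least six mutually singular periodic Gibbs measures of maximal entropy.
\end{theorem}

\begin{proof}
The argument for Theorem~\ref{thm:loc} applies with $s=0$, with $2$ in place of $N$, and with $\kappa\leq4$. In particular $\nu_M(f(x)^2)\leq C$. Take $M$ even.

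We compare absolute values, following~\cite{BHM}. Let $R'\supset R\cup\partial R$ be finite with even outer boundary. Under $\gamma^0_{R'}(\cdot,b^+)$, the function $u=|f|$ has weight $w_0(u)2^{k(u)}$, where $k(u)$ counts the components of $\{u>0\}$ which avoid $\partial R'$. The confined model on $R$ with zero boundary values is described by the same weight, on the functions $u$ which vanish at all even vertices outside $R$. Odd vertices always belong to $\{u>0\}$, so an even vertex only adds connections between them. Hence $k(u\vee u')+k(u\wedge u')\geq k(u)+k(u')$. The four functions theorem shows that $|f|$ is stochastically smaller under the zero boundary condition. Letting $R'\uparrow\Z^d$ and then $M\to\infty$ proves the first claim.

Let $\nu$ be a limit of the $\nu_M$, and reduce $f(\cdot-j\e_1)+j$ modulo $3$, for $0\leq j<6$. These six laws are periodic. They are Gibbs, because a change of the colouring inside a box lifts uniquely to a change of $f$ there. A colouring determines its lift up to $6\Z$, so they are mutually singular by the argument of Theorem~\ref{thm:zero}, applied to $\frac12(\bar f_n(0)+\bar f_n(\e_1))$.

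For the entropy, take the boundary values on $[0,L]^d$ with the most extensions, and reflect them periodically. Filling the cubes independently gives uniformly bounded homomorphisms whose entropy per vertex is within $O(1/L)$ of the topological entropy of the colourings. In a box of side $n$, these can be matched to any boundary condition of size $o(n)$ by changing $o(n^d)$ heights. The boundary conditions drawn from $\nu$ are of this size, so $\nu$ has maximal entropy.
\end{proof}

By~\cite[Theorem~1.1]{CPST}, the measures with zero boundary values therefore converge to a Gibbs measure for every $d\geq3$.

\section{Strict convexity of the surface tension}\label{sec:convex}

We return to the simplicial lattice, in any dimension $d\geq2$.

\begin{theorem}\label{thm:modulus}
Let $s_1,s_2\in\mathcal S$ have midpoint $s$. Suppose that $\delta:=\min_i\rho_i(s)$ and $\eps:=\max_i|\rho_i(s_1)-\rho_i(s_2)|$ are positive. Then
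\[\sigma(s_1)+\sigma(s_2)-2\sigma(s)\geq\exp(-C\delta^{-2d}\eps^{-1}).\]
\end{theorem}

\subsection{The cluster boundary swap}
We quote four facts from~\cite[Sections~4 and~7--9]{Lammers}. Write $\Ent_n$ for the Shannon entropy of the height differences in $\Pi_n$.

\begin{enumerate}
\item[(L1)] If $\max_{\Pi_n}|b_n-s|=o(n)$, then $\log|\Omega(\Pi_n,b_n)|=-\sigma(s)|\Pi_n|+o(n^d)$. By the variational principle and convexity, the same holds for dilates of any parallelepiped.
\item[(L2)] For each $s\in\mathcal S$ there is a shift-invariant gradient Gibbs measure $\mu_s$ of slope $s$ with $\mu_s(f(y)-f(x)-s(y-x)\geq Nu)\leq e^{-u^2/(2|x-y|)}$ for $u\geq0$.
\item[(L3)] Let $g=f_1-f_2$, and let $\mathcal G$ be the graph of edges on which $g$ is constant. Its components are the \emph{level sets}. They are the vertices of a tree whose edges, the \emph{boundaries}, partition the remaining lattice edges. Across a boundary, $g$ changes by $\pm N$. Exchanging the two gradients on any set of boundaries reverses these signs and gives a new pair of height functions, with the same tree and the same $\nabla(f_1+f_2)$.
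\item[(L4)] The measure $\mu:=\mu_{s_1}\times\mu_{s_2}$ is unchanged when the finite boundaries receive new independent uniform signs. Let $\hat\mu$ be obtained by doing this for all boundaries. Then $\hat\mu$ is shift-invariant, $\Ent_n(\hat\mu)=-(\sigma(s_1)+\sigma(s_2))|\Pi_n|+o(n^d)$, and $\hat\mu$-almost surely $\max_{\Pi_n}|f_i-f_i(0)-s|=o(n)$ for $i=1,2$.
\end{enumerate}

\subsection{Proof overview}
Sheffield and Lammers show that $\hat\mu$ is not Gibbs, by resampling a large box so as to create a trifurcation in the sense of Burton and Keane~\cite{BK}. We follow this plan, but resample only a thin set of about
\[k\asymp\delta^{-2d}\eps^{-1}\]
vertices. This creates a trifurcation with probability $e^{-Ck}$. The change can be detected in a box of side $e^{Ck}$, and Pinsker's inequality turns it into a gain of entropy.

\subsection{Detailed proof}
Here $\gamma_K$ acts independently on the two functions. For a connected set $K\subset\Pi_{L-1}$, let $T(K,L)$ be the following event: $g$ is constant on $K$, and the restriction of $\mathcal G$ to $\Pi_L\setminus K$ has three components which meet $\Pi_L\setminus\Pi_{L-1}$ and are joined to $K$ by an edge of $\mathcal G$.

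\begin{lemma}\label{lem:surgery}
There are an integer $k\leq C\delta^{-2d}\eps^{-1}$ and a connected set $K\ni0$ with $|K|\leq k$, such that $\hat\mu\gamma_K(T(K,L))\geq e^{-Ck}$ for all $L>k$.
\end{lemma}

\begin{proof}
\emph{Step 1: a short segment.} Put $\Sigma:=f_1+f_2$ and
\[A(x):=\{y:\Sigma(x)-\Sigma(y)=2\|x-y\|_+\}\ni x.\]
By~\eqref{eq:slack} and (L2), $\mu(y\in A(x))\leq2e^{-\delta^2|x-y|/2}$. Hence $W:=\mu(|A(0)|)\leq C\delta^{-2d}$. Set $k:=\lceil10W/\eps\rceil$, and let $i$ attain the maximum which defines $\eps$. Call $x$ \emph{good} if some segment $P=\{x,x+\g_i,\dots,x+l\g_i\}$ meets five infinite level sets and has $\sum_{y\in P}|A(y)|\leq k$.

The $\mu$-mean of $g(n\g_i)-g(0)$ is $\pm nN\eps$, and finite boundaries contribute nothing to it by (L4). An infinite boundary joins two infinite level sets. So the segment from $0$ to $n\g_i$ meets at least $n\eps$ infinite level sets on average. Group the first visits to these level sets into consecutive fives. This gives on average at least $n\eps/5-1$ disjoint subsegments. On average at most $(n+1)W/k$ of them have $\sum_y|A(y)|>k$. Dividing by $n$ and letting $n\to\infty$, we get $\mu(\text{$0$ is good})\geq\eps/10$.

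\emph{Step 2: the modification.} Suppose that $0$ is good, and take the shortest segment $P$ which shows this. Colour the tree properly in black and white, so that at least three of the five infinite level sets are white. Choose the signs of the boundaries and the additive constants so that the resulting pair $(\tilde f_1,\tilde f_2)$ has difference $0$ on white vertices and $-N$ on black vertices. Define
\[J:=\{y:\tilde f_1(x)-\tilde f_1(y)=\|x-y\|_+\text{ for some black }x\in P\}.\]
The function $\tilde f_1+N1_J$ is the maximum of $\tilde f_1$ and the cones $\tilde f_1(x)+N-\|x-\cdot\|_+$ over black $x\in P$. So it is a height function. Each cone equals $\tilde f_2$ at its apex and hence lies below $\tilde f_2$. Thus all vertices of $J$ are black, and $\tilde f_1+N1_J=\tilde f_2$ on $P\cup J$.

Since $J$ is black, we have $P\cup J\subset\bigcup_{x\in P}A(x)$, so $|P\cup J|\leq k$. This set is connected: if $y\in J$ on account of $x$, then $J$ contains every path from $y$ to $x$ made of $\|x-y\|_+$ steps $+\g_j$.

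Take an infinite self-avoiding path from $P$ in each of the three white level sets, and keep the part after its last visit to $P\cup J$. Only black vertices of $P\cup J$ are modified. So after the modification these paths are still attached to $P\cup J$ in $\mathcal G$, and they are still disconnected from each other outside it. The modified pair therefore lies in $T(P\cup J,L)$ for every $L>k$.

\emph{Step 3: the cost.} At most $C^k$ connected sets of size at most $k$ contain $0$. For one of them, $K$, the event that $0$ is good and $P\cup J=K$ has probability at least $C^{-k}\eps/10$. This event depends only on $\nabla\Sigma$. Given $\nabla\Sigma$, with $\hat\mu$-probability at least $2^{-2Nk}$, all boundaries incident to $K$ have the signs chosen in Step~2. In that case the modification of Step~2 is available, because it only involves edges incident to $K$. The kernel $\gamma_K$ selects it with probability at least $4^{-k}$. Since $\eps\geq1/k$, the product of the three probabilities is at least $e^{-Ck}$.
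\end{proof}

\begin{lemma}\label{lem:BK}
If $\ell$ is a multiple of $k$, then $\hat\mu(T(K,4\ell))\leq Ck^d/\ell$.
\end{lemma}

\begin{proof}
The $(\ell/k)^d$ sets $K+x$ with $x\in\Pi_\ell\cap2kX$ are disjoint subsets of $\Pi_{2\ell-1}$. In the restriction of $\mathcal G$ to $\Pi_{2\ell}$, contract each $K+x$ for which the translated event occurs. Removing any contracted vertex leaves three adjacent components which meet the shell $\Pi_{2\ell}\setminus\Pi_{2\ell-1}$. Take a spanning tree of each component, and repeatedly delete leaves which are not in the shell. The contracted vertices survive with degree at least three. Their number is therefore at most the number of leaves, which is at most $C\ell^{d-1}$. Take expectations and use shift-invariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
By the two lemmas there is $L=4\ell\leq e^{Ck}$ such that $\hat\mu$ and $\hat\mu\gamma_K$ differ by at least $e^{-Ck}$ on the event $T(K,L)$. Both measures give the same law to the differences on $\Pi_L\setminus K$, and the second is conditionally uniform on $K$. Hence
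\[\eta:=\Ent_L(\hat\mu\gamma_K)-\Ent_L(\hat\mu)\]
is their relative entropy on $\Pi_L$. Pinsker's inequality gives $\eta\geq e^{-Ck}$.

Tile $\Pi_n$, where $n=jL$, by $j^d$ translates of $\Pi_L$, and let $\mathcal K$ be the union of the corresponding translates of $K$. Condition on the differences on $\Pi_n\setminus\mathcal K$. Under $\hat\mu\gamma_{\mathcal K}$ the configurations on the translates of $K$ are then independent and uniform. Under $\hat\mu$ their joint conditional entropy is at most the sum of the individual ones, and each of these can only increase if we condition just inside its own translate of $\Pi_L$. Therefore
\[\Ent_n(\hat\mu)+j^d\eta\leq\Ent_n(\hat\mu\gamma_{\mathcal K}).\]
The resampling does not affect $\Pi_n\setminus\Pi_{n-1}$. By (L1), (L4), and bounded convergence, the right side is at most
\[O(n^{d-1})+\sum_{i=1,2}\hat\mu\big(\log|\Omega(\Pi_{n-1},f_i)|\big)=-2\sigma(s)|\Pi_n|+o(n^d).\]
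Inserting the value of $\Ent_n(\hat\mu)$ from (L4) gives $\sigma(s_1)+\sigma(s_2)-2\sigma(s)\geq\eta/|\Pi_L|\geq e^{-Ck}$.
\end{proof}

\section{The surface tension near a corner}\label{sec:flat}

Near a corner of $\mathcal S$, a sample is a dilute stack of non-crossing surfaces of dimension $d-1$. For $d\geq3$ these surfaces are so flat that they barely interact. This is the picture of entropic repulsion of Bricmont, El Mellouki, and Fr\"ohlich~\cite{BEF}. Let $s_\eps$ be the slope with tile densities $(\eps/d,\dots,\eps/d,1-\eps)$.

\begin{theorem}\label{thm:flat}
For $d\geq3$ and small $\eps>0$,
\[0\leq\sigma_d(s_\eps)-\eps\,\sigma_{d-1}(0)\leq Ce^{-c/\eps}.\]
In particular, $\sigma_d(s_\eps)+\sigma_d(s_{3\eps})-2\sigma_d(s_{2\eps})\leq Ce^{-c/\eps}$.
\end{theorem}

For $d=2$, the formula of~\cite{CKP} gives a correction of order $\eps^3$ instead.

\begin{lemma}\label{lem:thin}
In every dimension $d\geq2$ and for large $L$, at least $\exp(-\sigma(0)|\Pi_L|-CL^{d-1}\log L)$ functions in $\Omega(\Pi_L,\lfloor0\rfloor)$ satisfy $|f|\leq C\log L$.
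\end{lemma}

\begin{proof}
There is a shift-invariant gradient Gibbs measure $\mu$ with
\begin{equation}\label{eq:log}
\mu\big(\max\nolimits_{\Pi_n}|f-f(0)|>C\log n\big)\leq n^{-2}\qquad(n\geq2).
\end{equation}
For $d\geq3$ this follows from Corollary~\ref{cor:finite}. For $d=2$, the tiles along a lattice line form a discrete sine process, see~\cite{Kenyon}. Their number in a segment of length $n$ is distributed as a sum of independent Bernoulli variables of total variance $O(\log n)$, so~\eqref{eq:log} follows from Bernstein's inequality.

The Gibbs property, (L1), and~\eqref{eq:log} give $\Ent_n(\mu)\geq-\sigma(0)|\Pi_n|-o(n^d)$. Tiling a large box by translates of $\Pi_n$ and using subadditivity improves the error to $O(n^{d-1})$. The event in~\eqref{eq:log} accounts for at most $(1+n^{-2}|\Pi_n|)\log2$ of this entropy. So at least $\exp(-\sigma(0)|\Pi_n|-Cn^{d-1})$ restrictions of height functions to $\Pi_n$ are bounded in absolute value by $C\log n$.

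Take $n$ to be the integer part of $L-C'\log L$, with $C'$ large. Extend each restriction to $X$. Truncate it first between $\lfloor-C\log n\rfloor$ and $\lfloor C\log n\rfloor$, and then between the least and greatest elements of $\Omega(\Pi_L,\lfloor0\rfloor)$. By~\eqref{eq:ext}, its values on $\Pi_n$ do not change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Identify $X^d$ with $\Z^d$ through the basis $\g_1,\dots,\g_d$, and $X^{d-1}$ with $\Z^d/\Z\mathbf1$, where $\mathbf1=(1,\dots,1)$. Under the substitution $h(x):=(\sum_ix_i-f(x))/N$, height functions become nondecreasing functions $h:\Z^d\to\Z$ with $h(x+\mathbf1)\leq h(x)+1$. Put
\[f_k([x]):=\max\Big\{\sum\nolimits_iy_i:y\in x+\Z\mathbf1,\ h(y)\leq k\Big\}.\]
This identifies the functions $h$ which are unbounded above and below on each line $x+\Z\mathbf1$ with the pointwise strictly increasing sequences $(f_k)_{k\in\Z}$ of height functions on $X^{d-1}$. The function $\lfloor s_\eps\rfloor$ corresponds to the flat height functions $f_k=\lfloor kd/\eps\rfloor$. Each of these is an image of $\lfloor0\rfloor$ under some $\tau_{v,j}$.

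Let $\Pi_n$ now denote the box in $X^{d-1}$, and let
\[D_n:=\Big\{x\in\Z^d:[x]\in\Pi_n,\ 0\leq\sum\nolimits_ix_i<dn\Big\},\qquad|D_n|=n|\Pi_n|.\]
For $f\in\Omega(D_n,\lfloor s_\eps\rfloor)$, each $f_k$ lies in $\Omega(\Pi_n,\lfloor kd/\eps\rfloor)$, and it is flat unless $k$ lies in a fixed set of $\eps n+O(1)$ indices. Dropping the ordering constraint and using (L1) in both dimensions gives $\sigma_d(s_\eps)\geq\eps\,\sigma_{d-1}(0)$.

For the other inequality, apply Lemma~\ref{lem:thin} in dimension $d-1$ with $L=\lceil e^{c/\eps}\rceil$. For small $c$, the functions it provides differ from $\lfloor0\rfloor$ by less than $d/(3\eps)$. For each $1\leq k\leq\eps n-1$, pack $\Pi_n$ with translates of $\Pi_L$ which have the correct parity and are separated by bounded nonempty gaps. In each of them, replace the flat function $f_k$ by a translate of any function from the lemma. The sequence stays strictly increasing, and all these choices give distinct elements of $\Omega(D_n,\lfloor s_\eps\rfloor)$. Letting $n\to\infty$, we obtain
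\[-\sigma_d(s_\eps)\geq\eps\big(-\sigma_{d-1}(0)-CL^{-1}\log L\big).\qedhere\]
\end{proof}

\end{document}
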